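\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\sV}{\mathsf V}
\newcommand{\sU}{\mathsf U}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[A stable smooth Cauchy horizon]{A stable smooth Cauchy horizon for the Einstein--Yang--Mills--Higgs equations}
\author{Claude}
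\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that strong cosmic censorship fails, even in its $C^\infty$ form, for the Einstein--Yang--Mills--Higgs system in $3+1$ dimensions with zero cosmological constant and a suitably chosen smooth non-negative potential. There is an open set of asymptotically flat initial data on $\R^3$, subject to no symmetry, whose maximal globally hyperbolic developments extend across a Cauchy horizon as smooth solutions. The same holds on $\Sph^3$. No Sobolev regularity is lost at the horizon. We construct a stationary monopole whose Cauchy horizon has zero surface gravity, prove that perturbations decay exponentially to this same solution, and cross the horizon by a scaling argument.
\end{abstract}

\maketitle

\section{Introduction}

Penrose's strong cosmic censorship conjecture says that the maximal globally hyperbolic development of generic compact or asymptotically flat data for Einstein's equations, in vacuum or with reasonable matter, is inextendible; see \cite{VdM} for a survey. Its versions differ in the regularity required of an extension. The weakest one excludes only smooth extensions which solve the field equations. In this paper we give a counterexample to this weakest version.

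The matter consists of an $SO(3)$ connection $A$, with curvature $F$, and a Higgs field $\Phi=(\phi,\chi)\in\R^3\oplus\R$ made of an adjoint triplet and a singlet. We identify $\mathfrak{so}(3)$ with $(\R^3,\times)$, so that $D\Phi=(d\phi+A\times\phi,d\chi)$. For a metric $g$ of signature $(-,+,+,+)$, the minimally coupled equations are
\begin{equation}\label{EYMH}
\begin{split}
\Ric(g)_{\alpha\beta}&=q^2\bigl(F_{\alpha\gamma}\cdot F_\beta{}^\gamma-\tfrac14g_{\alpha\beta}F_{\gamma\delta}\cdot F^{\gamma\delta}\bigr)+D_\alpha\Phi\cdot D_\beta\Phi+V(\Phi)g_{\alpha\beta},\\
q^2D^\alpha F_{\alpha\beta}&=\phi\times D_\beta\phi,\qquad D^\alpha D_\alpha\Phi=\nabla V(\Phi).
\end{split}
\end{equation}
Here $1/q$ is the gauge coupling and $V$ is an $SO(3)$-invariant potential. If $V\geq0$, the dominant energy condition holds. An \emph{initial data set} consists of a Riemannian metric, a connection and a Higgs field on a $3$-manifold, together with the second fundamental form, the electric field and the normal derivative of $\Phi$, subject to the constraint equations. We measure the first three in $H^k$ and the last three in $H^{k-1}$. Our main result is:

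\begin{thm}\label{ThmMain}
For every $q>0$ there exist an invariant potential $V\in C_c^\infty(\R^4)$, $V\geq0$, and an integer $N$ with the following property. Let $\Sigma=\R^3$ or $\Sigma=\Sph^3$. There are a smooth complete initial data set $\mathfrak d_0$ on $\Sigma$ and a compact ball $\Sigma_0\subset\Sigma$ such that, for every smooth initial data set on $\Sigma$ which is sufficiently close to $\mathfrak d_0$ in $H^N\times H^{N-1}(\Sigma_0)$, the maximal globally hyperbolic development is a proper open subset of a connected $C^\infty$ solution of \eqref{EYMH}.

For $\Sigma=\R^3$, the data $\mathfrak d_0$ are exactly Schwarzschild outside a compact set.
\end{thm}

Nothing is assumed outside $\Sigma_0$, so these data form an open set in any of the usual topologies. We also show that data in $H^k\times H^{k-1}$, $k\geq N$, give solutions which are $H^k$ across the horizon; see Theorem~\ref{ThmStab}.

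Yang--Mills--Higgs fields are a standard example of well-behaved matter. Their equations are semilinear, and global regularity is known on Minkowski space for quartic potentials \cite{EM}; see \cite{CS} for Yang--Mills fields on curved backgrounds. Our potential is bounded with all its derivatives. The mechanism is unrelated to the naked singularities of dust \cite{Chr}: in the whole region we construct, all fields stay uniformly close to a smooth stationary solution.

The scope of the theorem should be stated clearly. The potential is built for the purpose, and the result is stable under changes of the data but is not claimed to be stable under changes of $V$. The strong energy condition fails, as it does wherever a positive potential dominates. The data on $\R^3$ contain a minimal sphere, so they do not describe collapse from a weak field. The theorem does not bear on the vacuum conjecture. It shows that no version of the conjecture for smooth data holds for all Yang--Mills--Higgs matter obeying the dominant energy condition.

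Our starting point is the theorem of Hintz and Vasy \cite{HV} on linear waves near the Cauchy horizon of Reissner--Nordstr\"om--de Sitter and slowly rotating Kerr--de Sitter black holes. A wave which decays at the rate $e^{-\alpha t}$ has regularity
\begin{equation}\label{HVreg}
H^{1/2+\alpha/\kappa_1-0}
\end{equation}
at the Cauchy horizon, whose surface gravity is $\kappa_1$. This led to a search for black holes with large $\alpha/\kappa_1$. Numerical work of Cardoso, Costa, Destounis, Hintz and Jansen \cite{CCDHJ} indicates that scalar waves lie in $H^1$ near extremality; for non-linear results in spherical symmetry, with decay prescribed on the event horizon, see \cite{CGNS}. Dias, Reall and Santos \cite{DRS} found, by numerical and approximate methods, that linearized Einstein--Maxwell perturbations reach any given finite order of regularity on suitable black holes. In all these examples $\kappa_1>0$, so \eqref{HVreg} is finite for each fixed black hole. Moreover, Dafermos and Shlapentokh-Rothman \cite{DSR} proved that generic rough linear waves lose regularity at these horizons, and proposed to rescue the conjecture by allowing rough data.

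For asymptotically flat black holes, the Kerr Cauchy horizon is $C^0$ stable \cite{DL}, which disproves the $C^0$ version of the conjecture given the stability of the exterior (see \cite{HKerr}). At higher regularity the known results support the conjecture: see \cite{LO} in spherical symmetry and the recent preprints \cite{Gur,LS,OAI} near Kerr. We know of no earlier open set of compact or asymptotically flat data with smoothly extendible developments for a field theory such as \eqref{EYMH}.

Formula \eqref{HVreg} suggests looking for $\alpha>0$ and $\kappa_1=0$. The idea that a degenerate inner horizon escapes the blue-shift instability is due, in the form closest to ours, to Carballo-Rubio, Di Filippo, Liberati, Pacilio and Visser \cite{CR}, who tested it with null shell models on metrics written down without field equations. To turn it into a counterexample one needs an actual solution, and one needs $\kappa_1=0$ to survive perturbation. For a black hole, a perturbation changes the final mass and angular momentum, and with them $\kappa_1$. We therefore use a spacetime with a regular center and a cosmological horizon, which turns out to have no such parameters.

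\subsection{Geometric setup}

In \S\ref{SecBg} we construct $V$ together with a stationary, spherically symmetric solution $(\bar g,\bar A,\bar\Phi)$ on
\[
\cM=\R_t\times\{x\in\R^3\colon r=|x|\leq r_{\max}\}.
\]
With $\omega=x/r$, its metric is
\begin{equation}\label{Metric}
\bar g=-\mu\,dt^2-2\nu\,dt\,dr+\frac{1-\nu^2}{\mu}\,dr^2+R^2d\omega^2,
\end{equation}
where $\mu,\nu,R$ depend on $r$. The function $\mu$ is positive on $[0,r_0)$ and has a simple zero at $r_0$, the \emph{cosmological horizon}. Beyond $r_0$ it is negative, except for a double zero at $r_1<r_{\max}$, the \emph{Cauchy horizon}. We have $\nu(r_0)=1$ and $\nu=-1$ near $r_1$. In $r>r_0$ the coordinate $r$ increases to the future. The generators of $\{r=r_1\}$ come in from $t=+\infty$, as they do inside a charged black hole.

We fix $\varrho$ slightly larger than $r_0$ and call $\{r\leq\varrho\}$ the \emph{core}. There $\bar g$ is close to the de Sitter metric and $dt$ is timelike. Let $B=\{t=0,\ r\leq\varrho\}$. For a small fixed $\ell_0>0$ and large $t_0$, put
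\begin{equation}\label{Omega}
\Omega=\{t>0,\ r<\varrho\}\cup\{t>t_0+r/\ell_0,\ r<r_{\max}\}.
\end{equation}
Sobolev spaces on $\cM$ refer to the coordinates $(t,x)$.

\begin{thm}\label{ThmStab}
There exist $N$ and $\alpha>0$ such that every initial data set on $B$ which is sufficiently close in $H^N\times H^{N-1}$ to that of $(\bar g,\bar A,\bar\Phi)$ is attained by a solution $(g,A,\Phi)$ of \eqref{EYMH} on $\Omega$, for some $t_0$, with the following properties.
\begin{enumerate}
\item $(g-\bar g,A-\bar A,\Phi-\bar\Phi)\in e^{-\alpha t}H^N(\Omega)$.
\item If the data lie in $H^k\times H^{k-1}$, $k\geq N$, the solution lies in $H^k_{\rm loc}(\Omega)$. In particular, smooth data give a smooth solution.
\item The future domain of dependence $\mathcal D$ of $B$ is a proper open subset of $\Omega$. Every point of $\Omega\setminus\mathcal D$ has the whole curve $\{r=0,\ t>0\}$, which has infinite proper length, in its chronological past.
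\end{enumerate}
\end{thm}

Part (3) shows that the boundary of $\mathcal D$ in $\Omega$ is a true Cauchy horizon, not an artifact of posing data only on $B$.

\subsection{Strategy of the proof}

We first construct the stationary solution and only then read off the potential. This device is common in cosmology \cite{EllisMadsen} and was used by Tao \cite{Tao} for wave systems. The core is a monopole of small amplitude $\eps$ which fills the static patch of de Sitter space; monopoles of horizon size were studied in \cite{BV,Maison}. Beyond the cosmological horizon the equations are those of a homogeneous cosmology, and we use the Higgs field as a control. We steer it slowly through geometries close to $\dS_2\times\Sph^2$, turning expansion into contraction. The contracting phase ends at a degenerate horizon.

In \S\ref{SecCore} we prove that perturbations of the core decay exponentially. At $\eps=0$ the linearized system is triangular, and all its non-decaying modes are pure gauge. We remove them with gauge source functions from a finite-dimensional space, an idea from \cite{HVKdS}. We apply the correction afresh on successive time intervals of fixed length. As in Fang's approach \cite{Fang}, the true equations hold at every stage, so neither constraint damping nor a Nash--Moser scheme is needed.

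In \S\ref{SecCH} we continue the solution through the Cauchy horizon. Following \cite{HV}, we solve on both sides of the horizon at once. The key point is that the near-horizon rescaling $\hat t=\ell t$, $\hat r=(r-r_1)/\ell$, familiar from extremal black holes \cite{KL}, keeps the background bounded as $\ell\to0$ and turns the decay rate $\alpha$ into $\alpha/\ell$. For small $\ell$ this beats the constant in the $H^k$ energy estimate, whatever $k$ is. This gives a non-linear form of \eqref{HVreg} at $\kappa_1=0$.

In \S\ref{SecData} we place the core behind a Schwarzschild throat, like the false vacuum bubbles of \cite{BGG}, and deduce Theorem~\ref{ThmMain}.

The system \eqref{EYMH} is invariant under $(g,q,V)\mapsto(c^2g,cq,c^{-2}V)$. We therefore take $q=4$ from now on.

\section{A monopole with a degenerate Cauchy horizon}\label{SecBg}

\subsection{The reduced equations}

Consider the ansatz
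\begin{equation}\label{Ansatz}
\bar g=-\mu\,dt_s^2+\mu^{-1}dr^2+R^2d\omega^2,\quad \bar A=(w-1)\,\omega\times d\omega,\quad\bar\Phi=(f\omega,\chi),
\end{equation}
with $\mu,R,w,f,\chi$ functions of $r$. Put
\[
S=R^2,\qquad m=q^2(1-w^2),\qquad p=S-m.
\]
We have $D\omega=w\,d\omega$. The eigenvalues of the Ricci tensor in the $t_s$, $r$ and spherical directions are
\[
-\frac{(S\mu')'}{2S},\qquad-\frac{(S\mu')'}{2S}-\frac{2\mu R''}{R},\qquad\frac{2-(\mu S')'}{2S}.
\]
Hence the Einstein and Yang--Mills equations are equivalent to
\begin{subequations}\label{Red}
\begin{align}
-2RR''&=S(f'^2+\chi'^2)+2q^2w'^2,\label{RedA}\\
1+\tfrac12(S\mu''-\mu S'')&=f^2w^2+q^2\mu w'^2+m^2/(q^2S),\label{RedB}\\
q^2(\mu w')'&=w(f^2-m/S),\label{RedC}
\end{align}
\end{subequations}
together with $V(\bar\Phi)=\sV$, where the function $\sV(r)$ is defined by
\begin{equation}\label{RedV}
S\sV=1-\tfrac12(\mu S')'-f^2w^2-m^2/(2q^2S).
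\end{equation}
We call a solution of \eqref{Red} a \emph{profile}. For any profile, the contracted Bianchi identity gives
\begin{equation}\label{Bianchi}
\sV'=(D^\alpha D_\alpha\bar\Phi)\cdot\bar\Phi'.
\end{equation}
If \eqref{RedC} holds, the right side of \eqref{RedB} equals $m/S-\frac12(\mu m')'$. Then \eqref{RedB} is equivalent to
\begin{equation}\label{Lin}
(S\mu'-\mu p')'+2p/S=0.
\end{equation}

\begin{rmk}
The equations imply $(S\mu')'=-2S\sV+2q^2\mu w'^2+m^2/(q^2S)$. Without the gauge field, $\sV\geq0$ would make $S\mu'$ non-increasing, and $\mu$ could not return to zero.
\end{rmk}

\subsection{The core}

De Sitter space is the profile $\mu=1-r^2$, $R=r$, $w=1$, $f=\chi=0$, with $\sV=3$. Let $f_0=r\sqrt{1-br^2}$. Then $\Box_{\dS}(f_0\omega)=\sU f_0\omega$, where
\[
\sU=-4-b\,\frac{5-7r^2}{1-br^2}-b^2\frac{r^2(1-r^2)}{(1-br^2)^2}.
\]
We fix $b>0$ so small that
\begin{equation}\label{ChoiceB}
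f_0'>0\text{ on }[0,2],\qquad\sU>-5\text{ and }\sU'>0\text{ on }(0,1].
\end{equation}
In the next lemma, $\cO(\eps^j)$ denotes a smooth even function on $[-2,2]$ of size $\eps^j$ in every $C^k$ norm.

\begin{lemma}\label{LemCore}
For small $\eps>0$ there is a profile on $[0,2]$ with $\chi(0)=0$ and
\begin{gather*}
\mu=1-r^2+r^4\cO(\eps^2),\quad R=r+r^3\cO(\eps^2),\quad w=1+r^2\cO(\eps^2),\\
f=\eps f_0\,(1+\cO(\eps^2)),\quad\chi'=\eps^{3/2}r\,(1+\cO(\eps)),\quad\sV=3+\cO(\eps^2).
\end{gather*}
\end{lemma}

\begin{proof}
Let $m=\eps^2(m_1r^2+m_2r^4)$ with $m_1=(2-b)/6$ and $m_2=-b/10$, and let $w=(1-m/q^2)^{1/2}$. The coefficients are chosen so that
\begin{equation}\label{mChoice}
m/r^2-\tfrac12((1-r^2)m')'=\eps^2f_0^2.
\end{equation}
Let $P=r^3/12+\dots$ be the odd function with $P'(0)=0$ and $P''=\frac12r(f_0'^2+\eps r^2)$. Put $R=r-\eps^2P+cr^3$, where $c=O(\eps^4)$ is chosen so that the cubic Taylor coefficient of $R$ is $R_3=-\eps^2/(12-2\eps^2m_1)$.

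Insert $\mu=1-r^2$ into the left side of \eqref{Lin}. The result is $\cO(\eps^2)$ and vanishes at $r=0$. Its $r^2$ coefficient is $-24R_3-2\eps^2+4\eps^2m_1R_3=0$. Thus $\mu=1-r^2+\mu_1$ solves \eqref{Lin} if
\[
\mu_1'-(p'/S)\mu_1=r^3G
\]
for a certain $G=\cO(\eps^2)$. We have $p'/S=\gamma/r+G_1'$ with $\gamma=2-2\eps^2m_1$ and $G_1=\cO(\eps^2)$. A solution is
\[
\mu_1=r^4e^{G_1(r)}\int_0^1y^{3-\gamma}(e^{-G_1}G)(yr)\,dy=r^4\cO(\eps^2).
\]

Define $f^2$ by \eqref{RedC}. Then \eqref{RedB} holds, and $f^2=\eps^2f_0^2+\cO(\eps^4)$ by \eqref{mChoice}. Evaluating \eqref{RedB} at $r=0$ gives $f^2(0)=0$. So $f^2$ has an odd square root of the stated form.

Define $\chi'^2$ by \eqref{RedA}. Then $\chi'^2=\eps^3r^2+\cO(\eps^4)$. The $r^2$ coefficient of \eqref{RedB} reads $-12R_3=f'(0)^2+2q^2w''(0)^2$, which says that $\chi'^2$ vanishes at $0$. This gives the form of $\chi'$. The form of $\sV$ follows from \eqref{RedV}.
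\end{proof}

In particular, $\mu$ has a single zero $r_0=1+O(\eps^2)$ in $[0,2]$, and it is simple.

\subsection{Continuation to a degenerate horizon}

\begin{prop}\label{PropProfile}
There is $\varrho_+\in(1,2)$ such that, for all small $\eps>0$, the restriction of the above profile to $[0,\varrho_+]$ extends to a smooth profile on an interval $[0,r_{\max}]$ with the following properties on $[\varrho_+,r_{\max}]$.
\begin{enumerate}
\item $R>0$, $\sV>0$, $\chi'>0$ and $f\geq f(\varrho_+)$.
\item $\mu<0$ except at one interior point $r_1$, where $\mu=\mu'=0$ and $\mu''<0$.
\end{enumerate}
\end{prop}

\begin{proof}
Where $\mu<0$, write $\mu=-a^2$ and $dr=a\,d\tau$. Denote $\tau$-derivatives by dots and put $H=\dot a/a$. Equations \eqref{Red} and \eqref{RedV} become
\begin{subequations}\label{KS}
\begin{align}
2R(H\dot R-\ddot R)&=S(\dot f^2+\dot\chi^2)+2q^2\dot w^2,\label{KSA}\\
S(\dot H+H^2)&=1+\tfrac12(\ddot S-H\dot S)-f^2w^2+q^2\dot w^2-m^2/(q^2S),\label{KSB}\\
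q^2(\ddot w+H\dot w)&=w(m/S-f^2),\label{KSC}
\end{align}
\end{subequations}
and
\begin{equation}\label{KSV}
S\sV=1+\tfrac12(\ddot S+H\dot S)-f^2w^2-m^2/(2q^2S).
\end{equation}
We recover $a$ and $r$ from $H$ by integration. In Steps 1 and 2 we construct a reference solution for $\eps=0$. It starts as de Sitter space, $R=\cosh\tau$ and $H=\coth\tau$. Constants $c,C>0$ and $O$-symbols are uniform in the small parameter $\delta$ introduced next.

\emph{Step 1: slowing the expansion.} Let $\tau_0>0$ be small. Keep $f=0$ and $w=1$, and solve \eqref{KSB} together with $\ddot R=\vartheta H\dot R$. Here the smooth function $\vartheta(\tau)$ falls from $1$ to $0$ on a very short interval starting at $\tau_0$. Afterwards $\dot R$ is a constant $\delta\in(0,2\tau_0)$, and \eqref{KSB} says that $h=RH>0$ solves
\[
R\dot h=1+\delta^2-h^2.
\]
The time needed to reach $R=5/4$ is at least $c/\delta$. At that time $h=1+O(\delta)$, uniformly in the positive initial value of $h$. Throughout this step, \eqref{KSA} defines a smooth function $\dot\chi^2\geq0$, and \eqref{KSV} gives $\sV>0$.

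\emph{Step 2: raising the Higgs field.} Keep $\dot R=\delta$. Prescribe $f$ as a fixed smooth non-decreasing function of $R$, equal to $0$ for $R\leq5/4$ and to $1/2$ for $R\geq7/4$. Equations \eqref{KSB} and \eqref{KSC} form a system $\dot Y=G(Y,R)+O(\delta)$ for $Y=(w,\dot w,H)$. For fixed $R\in[5/4,3]$, the field $G$ has the zero $Y_*(R)$ given by
\[
m=f^2S,\quad w>0,\quad\dot w=0,\quad H=\sqrt{1-f^2}/R.
\]
The linearization at $Y_*$ is block triangular. Its eigenvalues are $-2H$ and the roots of $\lambda^2+H\lambda+2w^2/S$, so they have negative real parts. Choose a quadratic Lyapunov function for it depending smoothly on $R$, and let $E$ be its value on $Y-Y_*(R)$. Then $\dot E\leq-cE+C\delta^2$ while $E$ is small.

Let $\tau_1$ be the time at which $R=2$. It follows that $Y=Y_*(R)+O(\delta)$ up to time $\tau_1+1$. By the equation, each derivative of $Y$ is $O(\delta)$. The left side of \eqref{KSA} is at least $c\delta$, while $\dot f^2+\dot w^2=O(\delta^2)$. So \eqref{KSA} defines $\dot\chi^2>0$. Moreover,
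\begin{equation}\label{Vslow}
S\sV=1-m/S+m^2/(2q^2S)+O(\delta),
\end{equation}
which is positive since $m/S\leq1/4+O(\delta)$.

\emph{Step 3: attaching the core.} Set $\varrho_+=\cosh\tau_0$, and normalize $\tau$ for the profile of Lemma~\ref{LemCore} by $\tau(\varrho_+)=\tau_0$. Let $\vartheta$ now be a cutoff which is $1$ near $\tau_0$ and has small support. For $\tau\geq\tau_0$ prescribe
\[
\dot f=\dot f_{\rm ref}+\vartheta\dot f_{\rm core}\geq0,\qquad\dot\chi^2=\dot\chi_{\rm ref}^2+\vartheta\dot\chi_{\rm core}^2+(1-\vartheta)\eps^3>0.
\]
Solve \eqref{KS} for $(R,\dot R,H,w,\dot w)$, starting from the values of the core at $\tau_0$. This continues the core smoothly. As $\eps\to0$ with $\delta$ fixed, $(R,H,w,f)$ converges in $C^\infty([\tau_0,\tau_1+1])$ to the reference solution. Hence $\sV>0$ for small $\eps$.

\emph{Step 4: new controls.} Put
\[
v=SH-\tfrac12\dot p,\qquad e=v^2-p.
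\]
Since $S\mu'-\mu p'=-2av$, equation \eqref{Lin} reads $\dot v+Hv=p/S$, or equivalently
\begin{equation}\label{vEq}
(S+v^2)\dot v=-e+\tfrac12v\dot e.
\end{equation}
We may therefore prescribe $R$ and $e$, solve \eqref{vEq}, and set
\[
p=v^2-e,\quad H=(v+\tfrac12\dot p)/S,\quad m=S-p,\quad w=(1-m/q^2)^{1/2}.
\]
If we define $f^2$ by \eqref{KSC} and $\dot\chi^2$ by \eqref{KSA}, and both are positive, we obtain a profile.

In what follows, $\dot R$ and $e$ will be $O(\delta)$ in $C^{10}$, and we will have $1\leq R\leq3$ and $S-v^2\geq1/2$. Under these conditions $m$ stays in a compact subset of $(0,q^2)$, and
\[
f^2=m/S+O(\delta)\geq c,\qquad H=v/S+O(\delta),\qquad\dot f,\dot w=O(\delta).
\]
Also \eqref{Vslow} holds, and $1-m/S=v^2/S+O(\delta)$, so $\sV\geq c$. Only the sign of $\dot\chi^2$ remains to be checked.

For $\eps$ small depending on $\delta$, the profile of Step 3 satisfies $\dot R=\delta+O(\delta^2)$ and $e=O(\delta)$ in $C^{10}([\tau_1,\tau_1+1])$, and $v=\sqrt3+O(\delta)$. On this interval we interpolate with a fixed cutoff to $\dot R=\delta$ and $e=100\delta$. We have $H\dot R-\ddot R\geq c\delta$, so $\dot\chi^2>0$.

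\emph{Step 5: from expansion to contraction.} Fix a smooth, odd, non-decreasing function $j$ with $j'(0)>0$ and $j=1$ on $[1/2,\infty)$. Take $e=100\delta$ and $\dot R=\delta j(v)$. Then
\[
\dot v=-\frac{100\delta}{S+v^2},\qquad\frac{dR}{dv}=-\frac{j(v)(S+v^2)}{100},\qquad H=\frac{v(1+\dot v)}{S}.
\]
We continue until $v=-1$. The second equation shows that $R$ is an even function of $v$ with $2\leq R\leq3$ in this range, so $S-v^2\geq1-O(\delta)$. It follows that $\dot v$, $w$ and $f$ are even functions of $v$, with $v$-derivatives bounded uniformly in $\delta$. Hence $\dot f^2+\dot w^2\leq C\delta^2v^2$. On the other hand,
\[
H\dot R-\ddot R=\delta Hj(v)-\delta j'(v)\dot v\geq c\delta v^2+c\delta^2j'(v).
\]
Thus $\dot\chi^2>0$, also at $v=0$.

On the next unit interval keep $\dot R=-\delta$ and interpolate $e$ to $0$. Here $H\leq-c$, so again $H\dot R-\ddot R\geq c\delta$ and $\dot\chi^2>0$. Call the final time $\tau_2$.

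\emph{Step 6: the horizon.} Keep $e=0$. Then $v=-1+O(\delta)$ is constant and $H=v/S$. Use $y=a/a(\tau_2)$ as the variable, so that $\pa_\tau=Hy\pa_y$. Fix $k\in C^\infty([-1,1])$ with $k'<0$ and $k=1/y$ near $y=1$. Prescribe $\dot R=-\delta yk(y)$, that is,
\[
\pa_yR=-\delta k(y)S/v.
\]
This equation is regular on all of $[-1,1]$. Thus $R,H,w,f,\sV$ are smooth on $[-1,1]$, with $y$-derivatives $O(\delta)$. We have $H\dot R-\ddot R=\delta Hy^2k'$. After division by $H^2y^2$, equation \eqref{KSA} becomes
\[
2R\delta k'/H=S\bigl((\pa_yf)^2+(\pa_y\chi)^2\bigr)+2q^2(\pa_yw)^2.
\]
Since $k'$ and $H$ are negative, this gives $(\pa_y\chi)^2\geq c\delta$.

Finally, $dr/dy=a(\tau_2)/H<0$ and $\mu=-a(\tau_2)^2y^2$. So $r$ is a smooth coordinate, and $\mu$ has a double zero at $y=0$. The equivalence of \eqref{Red} and \eqref{KS} holds for either sign of $a$. Hence \eqref{Red} holds for $y\neq0$, and by continuity at $y=0$. Let $r_1$ and $r_{\max}$ correspond to $y=0$ and $y=-1$, and take $\chi'>0$ throughout. Fixing first $\tau_0$ small and then $\eps$ small completes the proof.
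\end{proof}

\subsection{Construction of the spacetime and the potential}\label{SubsecPot}

Fix radii $1<\varrho_-<\varrho<\varrho'<\varrho_+$ independent of $\eps$. We assume that $r_0<\varrho_-$. Choose a smooth function $\nu(r)$ with $\nu=\sqrt{1-\mu}=r(1+r^2\cO(\eps^2))$ on $[0,\varrho_+]$ and $\nu=-1$ near $r_1$. The substitution $dt=dt_s-\nu\mu^{-1}dr$ turns \eqref{Ansatz} into \eqref{Metric}. By the parities in Lemma~\ref{LemCore}, $(\bar g,\bar A,\bar\Phi)$ is smooth on all of $\cM$.

We orient time so that $t$ increases to the future in $r\leq\varrho_+$. The covector $dr$ has square norm $\mu$, so it is causal in $r\geq r_0$. By continuity, $r$ increases along future timelike curves in this whole region. As $\eps\to0$, the metric in $r\leq\varrho_+$ converges in $C^\infty$ to
\[
g_\dS=-dt^2+|dx-x\,dt|^2.
\]

We next define $V$. In $r\leq\varrho_+$ write $\bar\Phi=\eps(f_\eps\omega,\chi_\eps)$. The map $x\mapsto f_\eps\omega$ is a diffeomorphism onto a ball. Through it we regard $\chi_\eps$, $\Box_{\bar g}\chi_\eps$ and $\eps^{-2}(\sV-\sV(0))$ as smooth radial functions $h_\eps$, $k_\eps$ and $\mathsf W_\eps$ of $\phi$. Put
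\[
W_\eps(\phi,\chi)=\mathsf W_\eps+k_\eps(\chi-h_\eps)+\tfrac12(\chi-h_\eps)^2,\qquad V_{\rm core}(\Phi)=\sV(0)+\eps^2W_\eps(\Phi/\eps).
\]
Along $\bar\Phi$, the function $V_{\rm core}$ has the value $\sV$ and the $\chi$-derivative $\Box_{\bar g}\chi$. By \eqref{Bianchi}, its gradient there is $D^\alpha D_\alpha\bar\Phi$. By Lemma~\ref{LemCore} and \eqref{Bianchi}, as $\eps\to0$ we have, in $C^\infty$,
\begin{equation}\label{Limit}
\eps^{-1}\bar\Phi\to\varphi_0=(f_0\omega,0),\qquad W_\eps\to W_0=\mathsf W_0(\phi)+\tfrac12\chi^2,
\end{equation}
where $\nabla\mathsf W_0(f_0\omega)=\sU f_0\omega$.

\begin{lemma}\label{LemPot}
For small $\eps>0$ there is an invariant $V\in C_c^\infty(\R^4)$, $V\geq0$, for which $(\bar g,\bar A,\bar\Phi)$ solves \eqref{EYMH} on $\cM$. In the cylinder $|\phi|\leq f(\varrho')$ it equals $\vartheta(\chi/\eps)V_{\rm core}$, where $0\leq\vartheta\leq1$ is supported in $(-2,2)$ and equals $1$ on $[-1,1]$.
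\end{lemma}

\begin{proof}
We have $f'(0)>0$, and $f,\chi'>0$ for $r>0$. So $\bar\Phi$ embeds the ball $\{r\leq r_{\max}\}$ as a compact invariant hypersurface $\mathcal X\subset\R^4$ with boundary. We need a function with value $\sV$ and gradient $D^\alpha D_\alpha\bar\Phi$ along $\mathcal X$. This vector is equivariant and orthogonal to the group orbits. By \eqref{Bianchi}, its tangential part is the gradient of $\sV$ on $\mathcal X$. Extending affinely along the normals gives such a function near $\mathcal X$. It is invariant, and positive near $\mathcal X$ because $\sV>0$. Multiply it by an invariant cutoff to make it compactly supported and non-negative.

Since $f\geq f(\varrho_+)$ for $r\geq\varrho_+$, the cylinder $|\phi|<f(\varrho_+)$ meets $\mathcal X$ only in the image of $\{r<\varrho_+\}$. In this cylinder $\vartheta(\chi/\eps)V_{\rm core}$ is non-negative and has the required $1$-jet along $\mathcal X$. Patch the two functions by a partition of unity in $f(\varrho')<|\phi|<f(\varrho_+)$.
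\end{proof}

\section{Non-linear stability of the core}\label{SecCore}

\subsection{Gauge fixing}\label{SubsecGauge}

The unknown is $\psi=(g-\bar g,\ A-\bar A,\ \eps^{-1}(\Phi-\bar\Phi))$. Define $\Upsilon(\psi)=(\Upsilon^g,\Upsilon^A)$ by
\[
\Upsilon^g_\gamma=g_{\gamma\delta}g^{\alpha\beta}(\Gamma(g)-\Gamma(\bar g))^\delta_{\alpha\beta},\qquad\Upsilon^A=g^{\alpha\beta}\bar\nabla_\alpha(A-\bar A)_\beta,
\]
where $\bar\nabla$ is the Levi-Civita connection of $\bar g$. Given a smooth \emph{gauge source} $\theta$, put $Z=(Z^g,Z^A)=\Upsilon(\psi)-\theta$. In \eqref{EYMH}, subtract $\nabla_{(\alpha}Z^g_{\beta)}$ from the left side of Einstein's equation and add $q^2D_\beta Z^A$ to the left side of the Yang--Mills equation. The result is a quasilinear wave system
\begin{equation}\label{Wave}
g^{\alpha\beta}\bar\nabla_\alpha\bar\nabla_\beta\psi=\mathcal N(\psi,\bar\nabla\psi,\theta,\bar\nabla\theta),\qquad\mathcal N(0)=0.
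\end{equation}
Its coefficients are stationary and are built tensorially from $(\bar g,\bar A,\bar\Phi)$.

We recall the usual properties of this reduction; see \cite{CB,Rin}. For every $\theta$, the divergence identities show that a solution of \eqref{Wave} satisfies $D^\alpha D_\alpha Z^A=0$, and that $\Box_gZ^g+\Ric(Z^g)$ is a contraction of $F$ with $DZ^A$. So $Z$ solves a linear homogeneous wave system. If $Z=0$, we have a solution of \eqref{EYMH}.

We call Cauchy data for \eqref{Wave} \emph{admissible} if, for $\theta=0$, they make $Z$ and $\nabla Z$ vanish on the initial surface. An initial data set gives admissible data as follows. Give the lapse, the shift and the time component of $A$ their background values, and solve $\Upsilon=0$ for their time derivatives. The constraints then give $\nabla Z=0$. This map is continuous in $H^k\times H^{k-1}$ for $k\geq6$, and it sends the background data to $0$.

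In this section we work on $[0,\infty)\times B$, and identify $B$ with the ball $\{r\leq\varrho\}$. The lateral boundary is spacelike and causal curves leave through it, so no boundary condition is needed. For small $\psi$ we have $V=V_{\rm core}$. By \eqref{Limit}, the coefficients of \eqref{Wave} converge in $C^\infty$ as $\eps\to0$. The limit, which we call the case $\eps=0$, is the gauge-fixed form of the Einstein--Yang--Mills system with cosmological constant $3$, together with a test field
\begin{equation}\label{Test}
D^\alpha D_\alpha\varphi=\nabla W_0(\varphi).
\end{equation}
Its background solution is $(g_\dS,0,\varphi_0)$.

\subsection{The red-shift estimate}

After division by $g^{tt}$, equation \eqref{Wave} takes the form
\begin{equation}\label{FirstOrder}
e_0\psi=\pi,\qquad e_0\pi=\mathsf a^{ij}\pa_i\pa_j\psi+\mathcal N_1(x,\psi,\pa_x\psi,\pi,\theta,\pa\theta),
\end{equation}
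with $e_0=\pa_t+\mathsf b^i\pa_i$. The coefficients $\mathsf a,\mathsf b$ depend on $(x,\psi)$. For $\eps=0$ and $\psi=0$ they are $\delta^{ij}$ and $x^i$. Let $\Psi=(\psi,\pi)$, and let $\|\cdot\|_k$ be the norm of $\cH^k=H^k(B)\times H^{k-1}(B)$. Let $|\theta(t)|_k$ be the supremum over $B$ of the spacetime derivatives of $\theta$ of order at most $k$.

\begin{lemma}\label{LemRed}
There are $N\geq6$ and $\eta>0$ with the following property. Suppose $0\leq\eps\leq\eta$, and $\Psi$ solves \eqref{FirstOrder} on a time interval $[0,T]$ with $\|\Psi\|_N+|\theta|_2\leq\eta$. If $k\geq N$ and $\Psi(0)\in\cH^k$, then
\begin{equation}\label{RedShift}
\|\Psi(t)\|_k^2\leq C_ke^{-2t}\|\Psi(0)\|_k^2+C_k\int_0^te^{-2(t-t')}\bigl(\|\Psi(t')\|_1^2+|\theta(t')|_k^2\bigr)\,dt',
\end{equation}
with $C_k$ independent of $T$ and $\eps$. The same estimate holds for the linearized system at $\eps=0$, without smallness assumptions.
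\end{lemma}

\begin{proof}
Let
\[
E_k=\sum_I\int_B\bigl(|\pa_I\pi|^2+\mathsf a^{ij}\pa_i\pa_I\psi\cdot\pa_j\pa_I\psi\bigr)dx,
\]
where $I$ runs over ordered $(k-1)$-tuples of spatial indices. Let $\eta'$ bound the $C^1$ norms of $\mathsf a^{ij}-\delta^{ij}$ and $\mathsf b^i-x^i$. We can make $\eta'$ small by taking $\eta$ small.

Commute $\pa_i\pa_I$ through the first equation of \eqref{FirstOrder} and $\pa_I$ through the second. Since $[\pa_i,x\cdot\pa_x]=\pa_i$, this produces the damping terms $-k\,\pa_i\pa_I\psi$ and $-(k-1)\pa_I\pi$. There are two other kinds of terms of top order. Those in which a single derivative falls on $\mathsf a$ or on $\mathsf b-x$ have total $L^2$ norm at most $Ck\eta'E_k^{1/2}$. Those in which all derivatives fall on one argument of $\mathsf b$ or $\mathcal N_1$ have norm at most $CE_k^{1/2}+C_k|\theta|_k$. Here $C$ does not depend on $k$. By Moser's inequalities and the $C^2$ bound on $\psi$, the remaining terms have norm at most $C_k(\|\Psi\|_{k-1}+|\theta|_k)$.

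On $\pa B$, the normal component of $\mathsf b$ is close to $\varrho>1$ and $\mathsf a$ is close to the identity. So the boundary term in the energy identity is non-positive, and
\[
\tfrac12\pa_tE_k\leq(-k+C+Ck\eta')E_k+C_kE_k^{1/2}\bigl(\|\Psi\|_{k-1}+|\theta|_k\bigr).
\]
Choose $\eta$ and $N$ so that the first coefficient is at most $-2$ for all $k\geq N$. The quantity $\tilde E=E_k+\|\Psi\|_1^2$ is equivalent to $\|\Psi\|_k^2$. By interpolation between $\cH^1$ and $\cH^k$,
\[
\pa_t\tilde E\leq-2\tilde E+C_k(\|\Psi\|_1^2+|\theta|_k^2).
\]
This gives \eqref{RedShift}. The linear case is the same.
\end{proof}

\subsection{Mode stability}

In this subsection $\eps=0$. A \emph{mode sum} is a finite sum of terms $t^je^{\lambda t}u(x)$ with $u\in C^\infty(B)$. We call it \emph{non-decaying} if $\Re\lambda\geq0$ in each term. A non-decaying mode sum which tends to $0$ as $t\to\infty$ vanishes.

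For a vector field $\xi$ and an $\R^3$-valued function $\zeta$, the \emph{pure gauge} perturbation
\[
\cG(\xi,\zeta)=(\cL_\xi g_\dS,\ -d\zeta,\ \xi\varphi_0+\zeta\times\varphi_0)
\]
solves the linearized field equations, without gauge fixing. Here $\zeta\times{}$ acts on the triplet. The fields $e^t\pa_i$ are Killing for $g_\dS$. Hence $e^t\pa_i\varphi_0$, and $\zeta\times\varphi_0$ with constant $\zeta$, are pure gauge solutions of
\begin{equation}\label{TestLin}
\Box_\dS u=W_0''(\varphi_0)u.
\end{equation}
We call them translations and rotations.

\begin{lemma}\label{LemTest}
Every non-decaying mode sum solving \eqref{TestLin} is a linear combination of translations and rotations.
\end{lemma}

\begin{proof}
Let $L_0=-\pa_i(\delta^{ij}-x^ix^j)\pa_j$ and $L=L_0+W_0''(\varphi_0)$. Then \eqref{TestLin} reads
\begin{equation}\label{TestPG}
\pa_t^2u+(2r\pa_r+3)\pa_tu+Lu=0.
\end{equation}
By \eqref{Limit}, $W_0''(\varphi_0)$ equals $1$ on the singlet and $\sU+(f_0\sU'/f_0')\,\omega\otimes\omega$ on the triplet.

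Each $SO(3)$-isotypic component of a mode $e^{\lambda t}u(x)$ solves a finite system of ordinary differential equations on $(0,\varrho]$, whose only singular point is a regular singular point at $r=1$. So a mode which vanishes to infinite order at $r=1$ is zero. In particular, a mode is determined by its restriction to the unit ball. All integrals below are over that ball.

\emph{The quadratic form.} Let $Q_0$, $Q_\sU$ and $Q$ be the quadratic forms of $L_0$, $L_0+\sU$ and $L$, on bounded functions with $Q_0<\infty$. The operator $L_0$ is symmetric on polynomials, and has the eigenvalue $n(n+3)$ on the orthogonal polynomials of degree $n$. By Bessel's inequality, $Q_0(v)\geq10\|v\|^2$ if $v$ is even with mean zero, and $Q_0(v)\geq18\|v\|^2$ if $v$ is odd and orthogonal to the linear functions. Since $\sU>-5$, the form $Q_\sU$ is positive definite on both spaces.

The three functions $f_0\omega_i$ are annihilated by $L_0+\sU$, and they span a complement of the second space in the odd functions. Hence $Q_\sU\geq0$ on odd functions, with equality only on their span. On triplets,
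\[
Q(v)=\sum_iQ_\sU(v^i)+\int\frac{f_0\sU'}{f_0'}|\omega\cdot v|^2,
\]
and even and odd functions are $Q$-orthogonal. By \eqref{ChoiceB} we conclude:
\begin{itemize}
\item $Q$ is positive definite on singlets and on even triplets of mean zero.
\item $Q\geq0$ on odd triplets. Equality forces $v=f_0M\omega$ for a matrix $M$ with $\omega\cdot M\omega=0$, so that $v$ is a rotation.
\end{itemize}
In particular, a subspace on which $Q$ is negative definite has dimension at most $3$.

\emph{The case $\Re\lambda>0$.} In $r<1$ we have $t=t_s+\frac12\log(1-r^2)$. So a mode equals $e^{\lambda t_s}v$, where $v=(1-r^2)^{\lambda/2}u$ and
\[
Lv+\lambda^2(1-r^2)^{-1}v=0.
\]
For such functions, integration by parts produces no boundary terms. Thus $\lambda$ is real and $Q(v)<0$, and modes with distinct $\lambda$ are $Q$-orthogonal. The three translations already span a negative definite subspace, so there are no other modes.

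A solution $e^{\lambda t_s}(t_sv_0+v_1)$ would satisfy
\[
(L+\lambda^2(1-r^2)^{-1})v_1=-2\lambda(1-r^2)^{-1}v_0.
\]
Pairing with $v_0$ gives $v_0=0$. Higher powers of $t$ reduce to this case on applying $\pa_t-\lambda$.

\emph{The case $\lambda\in i\R\setminus\{0\}$.} We use the identity
\begin{equation}\label{Flux}
\Re\int(2r\pa_r+3)u\cdot\bar u=\int_{r=1}|u|^2.
\end{equation}
Pair \eqref{TestPG} with $u$ and take the imaginary part. This gives $u=0$ on $r=1$. If we differentiate the mode equation $j$ times in $r$ and set $r=1$, the coefficient of $\pa_r^{j+1}u$ is $2(j+1+\lambda)\neq0$. By induction $u$ vanishes to infinite order at $r=1$, so $u=0$.

\emph{The case $\lambda=0$.} Suppose $Lu=0$. The singlet part vanishes and the odd triplet part is a rotation. If the even triplet part were non-zero, it would span, together with the functions $v$ of the three translations, a four-dimensional space of even triplets on which $Q\leq0$. That space would contain a non-zero element of mean zero, which is impossible.

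A solution $tu_0+u_1$ satisfies $(2r\pa_r+3)u_0+Lu_1=0$. Pairing with the rotation $u_0$ and using \eqref{Flux} gives $u_0=0$ on $r=1$. Hence $u_0=0$.
\end{proof}

\begin{prop}\label{PropMode}
Every non-decaying mode sum $(\dot g,\dot A,\dot\varphi)$ solving the linearized field equations at $\eps=0$ equals $\cG(\xi,\zeta)$ for some smooth $\xi,\zeta$.
\end{prop}

\begin{proof}
The field $\dot A$ solves Maxwell's equations on de Sitter space, and $\dot g$ solves the linearization of $\Ric(g)=3g$. We use conformal invariance, as in \cite{Fri}. In the coordinates $y^0=-e^{-t}$, $y=e^{-t}x$, the metric $(y^0)^2g_\dS$ is the Minkowski metric.

Let $\dot C$ be the linearized Weyl tensor, with all indices lowered. The tensors $d\dot A$ and $y^0\dot C$ solve the flat Maxwell and spin-$2$ equations. So their components in the coordinates $(y^0,y)$ solve the flat wave equation. The cylinder $[0,\infty)\times B$ is the set $\{-1\leq y^0<0,\ |y|\leq\varrho|y^0|\}$, which lies in the flat domain of dependence of $B$. These components are therefore bounded. The fields $\pa_t,\pa_{x^i}$ have size $O(e^{-t})$ in these coordinates. Hence, in the coordinates $(t,x)$, we have $d\dot A=O(e^{-2t})$ and $\dot C=O(e^{-3t})$. Both are non-decaying mode sums, so both vanish.

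Thus $\dot A=-d\zeta$, and $\dot g$ preserves the condition of constant curvature $1$ to first order. On a simply connected domain, such a $\dot g$ has the form $\cL_\xi g_\dS$; this is the exactness of the Calabi complex \cite{Cal,Kha}.

Some polynomial in $\pa_t$ annihilates $\dot g$. It therefore maps $\xi$ into the space of Killing fields, which is finite-dimensional and $\pa_t$-invariant. So $\xi$ is a mode sum. We may discard its terms with $\Re\lambda<0$. The same applies to $\zeta$. After subtracting $\cG(\xi,\zeta)$ we are left with $(0,0,u)$, where $u$ is a non-decaying mode sum solving \eqref{TestLin}. Now apply Lemma~\ref{LemTest}.
\end{proof}

\subsection{Exponential decay}

Let $\cS(t)$ be the solution semigroup of the linearization of \eqref{FirstOrder} at $\eps=0$, with $\theta=0$. Let $\cZ\subset\cH^N$ be the space of data whose solutions satisfy the linearized gauge condition $\dot\Upsilon=0$ for all $t\geq0$. It is closed and invariant.

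\begin{lemma}\label{LemFeedback}
There are $\gamma\in(0,1)$ and a bounded linear map $\Theta$ from $\cH^N$ to a finite-dimensional space of smooth gauge sources supported in $1/3\leq t\leq2/3$, with the following property. For $z\in\cZ$, the linearized solution with data $z$ and source $\Theta z$ satisfies $\|\Psi(t)\|_N\leq Ce^{-\gamma t}\|z\|_N$.
\end{lemma}

\begin{proof}
Lemma~\ref{LemRed} and the basic energy estimate give
\[
\|\cS(n)z\|_k\leq C_ke^{-n}\|z\|_k+C_{k,n}\|z\|_1,\qquad k\geq N.
\]
The inclusion $\cH^k\subset\cH^1$ is compact. By Hennion's theorem \cite{Hen}, such an inequality implies that the essential spectral radius of $\cS(1)$ on $\cH^k$ is at most $e^{-1}$. So the spectral projection $\Pi$ of $\cS(1)$ on $\cH^N$ for the complement of the open unit disc has finite rank, and $\|\cS(t)(1-\Pi)\|\leq Ce^{-\gamma t}$ for some $\gamma\in(0,1)$.

For large spectral parameter the resolvent is a Neumann series. There it preserves $\cZ$, and it restricts to the resolvent on $\cH^k$. By analytic continuation the same holds for $\Pi$. Since $\cH^k$ is dense in $\cH^N$ and $\Pi$ has finite rank, $\Pi\cH^N=\Pi\cH^k\subset\cH^k$ for all $k$. Thus data in the range of $\Pi$ are smooth and generate non-decaying mode sums.

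If $z\in\Pi\cZ\subset\cZ$, its solution solves the linearized field equations. By Proposition~\ref{PropMode} it equals $\cG(\xi,\zeta)$, and we can choose $\xi,\zeta$ linearly in $z$. Let $\vartheta(t)$ be $1$ for $t\leq1/3$ and $0$ for $t\geq2/3$. Then $\cG(\vartheta\xi,\vartheta\zeta)$ has data $z$, vanishes for $t\geq2/3$, and solves the linearized gauge-fixed system with the source
\[
\Theta_0z:=\dot\Upsilon\bigl(\cG(\vartheta\xi,\vartheta\zeta)\bigr).
\]
This source is supported in $1/3\leq t\leq2/3$. Extend $\Theta_0$ linearly to the range of $\Pi$, and put $\Theta=\Theta_0\Pi$.
\end{proof}

\begin{prop}\label{PropDecay}
There are $\alpha,\eta_1>0$ such that the following holds for $0<\eps\leq\eta_1$. Let $z$ be admissible, with $\|z\|_N\leq\eta_1$. Then there is a smooth gauge source $\theta$ on $\cM$, supported in $t>0$ and with all derivatives $O(e^{-2\alpha t})$, such that \eqref{Wave} has a solution on $[0,\infty)\times B$ with data $z$ and $Z=0$. If $z\in\cH^k$, $k\geq N$, then $\psi\in e^{-\alpha t}H^k([0,\infty)\times B)$.
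\end{prop}

\begin{proof}
Let $T\geq1$. By Cauchy stability, if $\eps$ and $\|z\|_N$ are small depending on $T$, the solution with data $z$ and source $\Theta z$ exists on $[0,T]$ and satisfies $\|\Psi(t)\|_N\leq C_T\|z\|_N$. If $z$ is admissible, then $Z=0$ and $\Psi(T)$ is admissible. We claim that, for suitable $T$ and $\eta_1$,
\begin{equation}\label{Half}
\|\Psi(T)\|_N\leq\tfrac12\|z\|_N.
\end{equation}

Fix $T$, and consider any sequences $\eps_n\to0$ and $z_n\neq0$, with $z_n$ admissible for $\eps_n$ and $d_n=\|z_n\|_N\to0$. The functions $\Psi_n/d_n$ are bounded in $C([0,T];\cH^N)\cap C^1([0,T];\cH^{N-1})$. Along a subsequence, $z_n/d_n$ converges weakly to some $z$ with $\|z\|_N\leq1$, the sources $\Theta z_n/d_n$ converge in $C^\infty$ to $\Theta z$, and $\Psi_n/d_n$ converges in $C([0,T];\cH^{N-1})$.

The limit solves the linearized system at $\eps=0$, with data $z$ and source $\Theta z$. It satisfies $\dot\Upsilon=0$ for $t\leq1/3$. So $z\in\cZ$, by the linearized wave system for $Z$. We apply \eqref{RedShift} to $\Psi_n$, pass to the limit in the integral, and use Lemma~\ref{LemFeedback}. Along the subsequence,
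\[
\limsup d_n^{-2}\|\Psi_n(T)\|_N^2\leq Ce^{-2T}+C\int_0^Te^{-2(T-t)}e^{-2\gamma t}dt\leq C'e^{-2\gamma T},
\]
with $C'$ independent of $T$ and of the sequences. Choose $T$ with $C'e^{-2\gamma T}<1/4$. Then no such sequence consists of counterexamples to \eqref{Half}. This proves the claim.

Now iterate, using on $[nT,(n+1)T]$ the time translate of $\Theta\Psi(nT)$. We obtain a global solution with $Z=0$. With $2\alpha=T^{-1}\log2<1$, it satisfies
\[
\|\Psi(t)\|_N+|\theta(t)|_k\leq C_ke^{-2\alpha t}\|z\|_N\quad\text{for all }k.
\]
If $z\in\cH^k$, then \eqref{RedShift} gives $\|\Psi(t)\|_k=O(e^{-2\alpha t})$. The equation gives the same bound for time derivatives. Finally, we extend $\theta$ to $\cM$ by extending a basis of the range of $\Theta$.
\end{proof}

From now on $\eps$, and hence $V$, is fixed.

\section{Regularity at the Cauchy horizon}\label{SecCH}

\subsection{Propagation through a slab}

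Let $\hat t$ and $\hat r$ be increasing affine functions of $t$ and $r$, respectively. A \emph{slab} is a region $\{\hat r_-\leq\hat r\leq\hat r_+\}$ in $\cM\cap\{r\geq\varrho_-\}$, together with a number $\hat r_\circ\in(\hat r_-,\hat r_+)$ and a function $\sigma=c\hat t-\hat r$, where $0<c\leq1$. We measure and differentiate tensors with the metric $d\hat t^2+d\hat r^2+d\omega^2$. A family of slabs with fixed $\hat r_\pm,\hat r_\circ$ is \emph{uniform} if:
\begin{itemize}
\item $\bar g,\bar g^{-1},\bar A,\bar\Phi$ are uniformly bounded with all derivatives;
\item $d\sigma$ is uniformly timelike, and $\sigma$ decreases to the future;
\item $d\hat r$ is uniformly timelike on $[\hat r_-,\hat r_\circ]$ and at $\hat r_+$.
\end{itemize}
On the part of a slab where $\sigma\geq\sigma_0$, put
\[
\|u\|_{k,\beta}^2=\sum_{j\leq k}\int e^{2\beta\sigma}|\nabla^ju|^2.
\]
This region has the past boundary $\hat r=\hat r_-$ and the future boundaries $\hat r=\hat r_+$ and $\sigma=\sigma_0$. Its end $\sigma=\infty$ lies in the past.

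\begin{lemma}\label{LemSlab}
For each uniform family and each $k\geq N$ there is $\beta_k$ such that the following holds for every slab in the family and every $\beta\geq\beta_k$. Suppose $\|\theta\|_{k,\beta}<\infty$. Let $\psi_-$ solve \eqref{Wave} with $Z=0$ for $\hat r_-\leq\hat r\leq\hat r_\circ$ and large $\sigma$, with $\|\psi_-\|_{k,\beta}<\infty$. Then, for large $\sigma_0$, it extends to a solution $\psi$ on $\{\hat r_-\leq\hat r\leq\hat r_+,\ \sigma\geq\sigma_0\}$ with $Z=0$ and $\|\psi\|_{k,\beta}<\infty$. Any extension which solves \eqref{Wave} and has finite $\|\cdot\|_{N,\beta}$ norm agrees with $\psi$ for large $\sigma$.
\end{lemma}

\begin{proof}
Constants $C_k$ are uniform in the family and in $\beta$. Constants $C'$ may depend on the slab, on $k$ and on $\beta$. By stationarity, neither depends on $\sigma_0$. Write \eqref{Wave} as $\mathcal P_\psi\psi=\mathcal R(\psi)$, where
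\[
\mathcal P_\psi=\mathcal P_0+(g^{\alpha\beta}-\bar g^{\alpha\beta})\bar\nabla_\alpha\bar\nabla_\beta
\]
and $\mathcal P_0$ is the linearized operator at $\psi=0$, $\theta=0$. The term $\mathcal R$ is a smooth function of $(\psi,\nabla\psi,\theta,\nabla\theta)$. For $\theta=0$ it vanishes quadratically in $(\psi,\nabla\psi)$.

Let $\mathcal K$ be the set of $\tilde\psi$ with $\|\tilde\psi\|_{k,\beta}\leq1$ and $\tilde\psi=\psi_-$ for $\hat r\leq\hat r_\circ$. It is complete for $\|\cdot\|_{1,\beta}$. It is non-empty for large $\sigma_0$, because $\|\psi_-\|_{k,\beta}\to0$ as $\sigma_0\to\infty$. Its elements have unweighted $H^k$ norm at most $e^{-\beta\sigma_0}$.

Let $\tilde\psi\in\mathcal K$, and let $u$ vanish near $\hat r_-$ and have finite norm. We use the standard energy identity for $\mathcal P_{\tilde\psi}$ with the timelike multiplier $e^{2\beta\sigma}\operatorname{grad}_{\bar g}\sigma$, including $|u|^2$ in the energy. The derivative of the weight gives a coercive term of size $\beta$. The terms on the two future boundaries have the same sign as this term. The flux at large $\sigma$ tends to zero along a sequence. Commuting with $\pa_{\hat t}$, $\pa_{\hat r}$ and the rotations, we get for $j=1$ and $j=k$
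\[
\beta\|u\|_{j,\beta}\leq C_k\|\mathcal P_{\tilde\psi}u\|_{j-1,\beta}+(C_k+C'e^{-\beta\sigma_0})\|u\|_{j,\beta}.
\]
The last term contains the commutators with the coefficients of $\mathcal P_{\tilde\psi}-\mathcal P_0$, which we estimate by the Sobolev product rule. If $\beta\geq C_k+2$ and $\sigma_0$ is large, it follows that
\begin{equation}\label{SlabEst}
\|u\|_{j,\beta}\leq C_k\|\mathcal P_{\tilde\psi}u\|_{j-1,\beta}.
\end{equation}
The same holds on the part $\hat r\leq\hat r_\circ$ of the slab.

We can therefore solve $\mathcal P_{\tilde\psi}u=h$ uniquely, with the bound \eqref{SlabEst}, whenever $h$ vanishes near $\hat r_-$ and $\|h\|_{k-1,\beta}<\infty$. To do so, cut off $h$ at large $\sigma$, solve with zero data on the past boundary, and remove the cutoff using \eqref{SlabEst}.

Let $\vartheta(\hat r)$ equal $1$ near $\hat r_-$ and be supported in $\hat r<\hat r_\circ$. Define $\mathcal T\tilde\psi=\vartheta\psi_-+u$, where
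\[
\mathcal P_{\tilde\psi}u=(1-\vartheta)\mathcal R(\tilde\psi)-[\mathcal P_{\tilde\psi},\vartheta]\psi_-.
\]
Then $\mathcal P_{\tilde\psi}\mathcal T\tilde\psi=\mathcal R(\tilde\psi)$. By uniqueness, $\mathcal T\tilde\psi=\psi_-$ for $\hat r\leq\hat r_\circ$. The commutator has order one, so
\[
\|\mathcal T\tilde\psi\|_{k,\beta}\leq C'\bigl(\|\psi_-\|_{k,\beta}+\|\theta\|_{k,\beta}+e^{-\beta\sigma_0}\bigr).
\]
This tends to $0$ as $\sigma_0\to\infty$. By \eqref{SlabEst} with $j=1$ and the embedding $H^k\subset C^2$,
\[
\|\mathcal T\tilde\psi_1-\mathcal T\tilde\psi_2\|_{1,\beta}\leq C'e^{-\beta\sigma_0}\|\tilde\psi_1-\tilde\psi_2\|_{1,\beta}.
\]
For large $\sigma_0$, the map $\mathcal T$ is thus a contraction of $\mathcal K$, and its fixed point is the desired solution. The same difference estimate proves the uniqueness statement.

Finally, $Z$ vanishes for $\hat r\leq\hat r_\circ$ and has finite $\|\cdot\|_{k-1,\beta}$ norm. It solves a linear homogeneous wave system whose coefficients tend to their background values as $\sigma\to\infty$. After increasing $\beta_k$ and $\sigma_0$, the estimate \eqref{SlabEst} with $j=1$ holds for that system too. Hence $Z=0$.
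\end{proof}

\subsection{Crossing the horizon}

\begin{prop}\label{PropCross}
For some $t_0$, the solution of Proposition~\ref{PropDecay} extends to $\cM\cap\{t\geq t_0\}$, with $Z=0$ and $\psi\in e^{-\alpha t}H^N$. If $z\in\cH^k$, then this extension lies in $e^{-\alpha t}H^k(\{t\geq t_k\})$ for some $t_k$.
\end{prop}

\begin{proof}
We use two kinds of uniform families, indexed by small $\ell>0$.

(a) On a fixed compact interval in $[\varrho_-,r_{\max}]\setminus\{r_1\}$, take $\hat t=t$, $\hat r=r$ and $\sigma=\ell t-r$. This family is uniform because $dr$ is timelike.

(b) Near $r_1$, take
\[
\hat t=\ell t,\quad\hat r=(r-r_1)/\ell\in[-1,1],\quad\hat r_\circ=-1/2,\quad\sigma=\hat t-\hat r.
\]
Since $\nu=-1$ here, \eqref{Metric} becomes
\[
\bar g=-\hat\mu\,d\hat t^2+2\,d\hat t\,d\hat r+R(r_1+\ell\hat r)^2d\omega^2,\qquad\hat\mu=\ell^{-2}\mu(r_1+\ell\hat r).
\]
Because $\mu(r_1)=\mu'(r_1)=0$, the function $\hat\mu\leq0$ converges in $C^\infty$ to $\frac12\mu''(r_1)\hat r^2$. The connection $\bar A$ has only angular components, so $\bar A$ and $\bar\Phi$ converge too. The square norms of $d\hat r$ and $d\sigma$ are $\hat\mu$ and $\hat\mu-2$. Also $\sigma$ decreases along the future null vector $\pa_{\hat r}$. So this family is uniform.

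In both cases take $\beta=\alpha/\ell$. On each slab, finiteness of $\|\cdot\|_{k,\beta}$ is then the same as membership in $e^{-\alpha t}H^k$. Given $k$, we have $\beta\geq\beta_k$ once $\ell$ is small.

Suppose $z\in\cH^k$, and choose such an $\ell$ for (b). We apply Lemma~\ref{LemSlab} three times:
\begin{itemize}
\item by (a), to extend from $[\varrho_-,\varrho]$ to $[\varrho_-,r_1-\ell/2]$;
\item by (b), to extend from $[r_1-\ell,r_1-\ell/2]$ to $[r_1-\ell,r_1+\ell]$;
\item by (a), to extend from $[r_1+\ell/2,r_1+\ell]$ to $[r_1+\ell/2,r_{\max}]$.
\end{itemize}
In the first and third steps the parameter of the family is chosen after $\ell$. This gives an extension in $e^{-\alpha t}H^k$ for large $t$.

Let $\psi$ be the extension obtained for $k=N$. Apply the uniqueness statement of Lemma~\ref{LemSlab} in turn on the three slabs used for $k$. It shows that the $H^k$ extension agrees with $\psi$ for large $t$.
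\end{proof}

\begin{rmk}
Step (b) is where the degeneracy of the horizon is used. If $\mu'(r_1)\neq0$, then $\hat\mu$ has size $\kappa_1/\ell$, and the constant in the energy estimate grows with $\beta=\alpha/\ell$. This is the competition expressed by \eqref{HVreg}.
\end{rmk}

\subsection{Causal structure}

\begin{proof}[Proof of Theorem~\ref{ThmStab}]
By \S\ref{SubsecGauge}, the initial data give small admissible data $z$. Propositions~\ref{PropDecay} and \ref{PropCross} give a solution of \eqref{EYMH} satisfying (1).

The square norm of $d(\ell_0t-r)$ for $\bar g$ is $\mu-2\ell_0$ near $r_1$ and $\mu+O(\ell_0)$ elsewhere. Fix $\ell_0$ so small that it is negative on $[\varrho_-,r_{\max}]$, and put $\sigma=\ell_0t-r$. Increase $t_0$ so that, for $t\geq t_0$ and for the metric $g$, the covector $d\sigma$ is uniformly timelike in $r\geq\varrho_-$ and $dr$ is timelike near $r_{\max}$. Define $\Omega$ by \eqref{Omega}.

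Consider a past-directed, past-inextendible causal curve in $\Omega$. If it enters $r<\varrho$, it stays there and reaches $B$, because $dr$ is timelike near $r=\varrho$ and $dt$ is uniformly timelike in the core. Otherwise $\sigma$ increases along it, and it stays away from $r_{\max}$. If $\sigma$ were bounded on it, the curve would have an endpoint in $\Omega$. Hence
\begin{equation}\label{Dich}
\text{the curve either reaches }B,\text{ or }t\to\infty\text{ along it.}
\end{equation}

To prove (2), note that $\psi$ is $H^k_{\rm loc}$ in $\{r\leq\varrho\}\cup\{t\geq t_k\}$. The rest of $\Omega$ lies in a compact set $\{r\geq\varrho_-,\ \ell_0t_0\leq\sigma\leq\sigma_k\}$. For large $\sigma_k$, this set has spacelike boundary, and a neighborhood of its past boundary lies in the region where $\psi$ is $H^k$. Since $\psi\in H^N$ on this set, persistence of regularity for quasilinear wave equations gives $\psi\in H^k$ on it.

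We turn to (3). The set $\mathcal D$ is open, as the domain of dependence of an acausal hypersurface \cite[Chapter~14]{ON}. It contains the past in $\Omega$ of each of its points. Consider the curve $r=r_1+c/t$, with $\omega$ fixed and $c>0$ small. Its velocity has square norm
\[
-\mu(r_1+c/t)-2c/t^2+O(e^{-\alpha t})\leq(Cc^2-2c)/t^2+O(e^{-\alpha t})
\]
for $g$. This is negative for large $t$. So the curve is past-directed timelike, past-inextendible, and does not reach $B$. Hence $\mathcal D\neq\Omega$.

Let $\gamma(t)=(t,0)$. This curve lies in $\mathcal D$ and has infinite proper length, since $g(\pa_t,\pa_t)\to-1$ along it. At every $r\in[0,r_{\max}]$ there is a radial vector with $dr>0$ which is future timelike for $\bar g$. By convexity, there is a smooth function $h$ on $[0,r_{\max}]$ such that $\pa_r+h(r)\pa_t$ is future timelike for $\bar g$. It is then future timelike for $g$ when $t$ is large. Following its integral curves, we see that $\gamma(t-C)$ lies in the chronological past of $(t,x)\in\Omega$ for all large $t$. By \eqref{Dich}, a point of $\Omega\setminus\mathcal D$ has points with arbitrarily large $t$ in its causal past. So all of $\gamma$ lies in its chronological past.
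\end{proof}

\section{Complete initial data}\label{SecData}

\subsection{Construction of the data}

The zero $r_0$ of $\mu$ is simple. So the stationary solution in $r\leq\varrho_+$ has a Kruskal extension, with null coordinates $\mathsf u,\mathsf v$ increasing to the future. The product $\mathsf{uv}$ is a smooth increasing function of $r$ which vanishes at $r_0$. The region $\cM\cap\{r\leq\varrho_+\}$ is $\{\mathsf u>0\}$. There $\mathsf u$ is $e^{\kappa_0t}$ times a positive function of $r$, where $\kappa_0=|\mu'(r_0)|/2$.

The slice $\{\mathsf u+\mathsf v=0\}$ is a $3$-sphere made of two copies of $\{r\leq r_0\}$. On it the second fundamental form, the electric field and the normal derivative of $\Phi$ vanish. This defines $\mathfrak d_0$ for $\Sigma=\Sph^3$.

The induced metric is $ds^2+R^2d\omega^2$, where $s$ is the signed distance from the equator $r=r_0$, with $s<0$ in $\cM$. As $\eps\to0$ we have $R\to\cos s$. Let $s_0=1/100$ and $\Sigma_0=\{s\leq s_0\}$.

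For $\Sigma=\R^3$ we keep these data on $\Sigma_0$. On $[s_0,2s_0]$ we interpolate $(f,\chi,w)$ to the constants $(0,-2\eps,1)$ with a fixed cutoff, and we keep these values for $s\geq2s_0$. All momenta remain zero, so only the Hamiltonian constraint has to be solved. It reads
\begin{gather*}
2RR_{ss}=1-R_s^2-R^2\mathcal E,\\
\mathcal E=V+\tfrac12(f_s^2+\chi_s^2)+\frac{f^2w^2+q^2w_s^2}{R^2}+\frac{m^2}{2q^2R^4},
\end{gather*}
and we use it to continue $R$. By Lemma~\ref{LemPot}, if $\eps$ was chosen small enough, then $0\leq\mathcal E\leq4$ on $[s_0,2s_0]$ as long as $R\geq1/2$. So the solution exists on this short interval, with $|R-1|\leq1/4$ and $|R_s|\leq1/4$.

For $s\geq2s_0$ we have $\mathcal E=0$. Then $2M=R(1-R_s^2)$ is a positive constant, and $R_{ss}=M/R^2$. Thus $R\geq2M$ exists for all $s$ and tends to infinity. It describes the time-symmetric slice of the Schwarzschild metric of mass $M$. This defines $\mathfrak d_0$ on $\R^3$.

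\subsection{Extension of the maximal development}

We use two standard facts about the Cauchy problem; see \cite{CBG,CB,Rin}. First, smooth data have a maximal globally hyperbolic development, unique up to diffeomorphisms and gauge transformations. Second, suppose that it contains a compact acausal spacelike hypersurface with boundary. Then every globally hyperbolic development of the data induced on the interior of this hypersurface embeds into it. (Such a hypersurface is part of a spacelike Cauchy surface \cite{BS}.)

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
In the Kruskal extension, $\Sigma_0=\{\mathsf u+\mathsf v=0,\ \mathsf v\leq\mathsf v_0\}$ with $\mathsf v_0>0$. Its future domain of dependence contains $\{\mathsf u+\mathsf v\geq0,\ \mathsf v<\mathsf v_0\}$. On $\{t=t_1,\ r\leq\varrho_+\}$ we have $\mathsf u\geq ce^{\kappa_0t_1}$ and $|\mathsf v|\leq Ce^{-\kappa_0t_1}$. After a translation of $t$, the acausal ball $B$ therefore lies in the interior of this domain of dependence.

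Let $\mathfrak d$ be a smooth initial data set close to $\mathfrak d_0$ in $H^N\times H^{N-1}(\Sigma_0)$, and let $\cM_{\mathfrak d}$ be its maximal development. We apply Cauchy stability to \eqref{Wave}, with $\theta=0$, on a compact region between $\Sigma_0$ and $B$. It shows that $\cM_{\mathfrak d}$ contains an acausal spacelike copy of $B$, whose smooth data are close in $H^N\times H^{N-1}$ to those of the stationary solution. Theorem~\ref{ThmStab} gives a smooth solution on $\Omega$. By the second fact above, there is an open embedding of solutions $\iota\colon\mathcal D\to\cM_{\mathfrak d}$.

Glue $\Omega$ to $\cM_{\mathfrak d}$ along $\iota$, and glue the bundles by the accompanying gauge transformation. We claim that the resulting space is Hausdorff. If not, there are points $p_n\in\mathcal D$ converging to some $p\in\Omega\setminus\mathcal D$ such that $\iota(p_n)$ converges in $\cM_{\mathfrak d}$. By Theorem~\ref{ThmStab}(3), for each $T$ the point $\gamma(T)$ lies in the chronological past of $p$, and hence of $p_n$ for large $n$. The connecting curves lie in $\mathcal D$. Since $\gamma$ has infinite length, the Lorentzian distance from $\iota(\gamma(1))$ to $\iota(p_n)$ tends to infinity. This is impossible, because the Lorentzian distance in a globally hyperbolic spacetime is finite and continuous \cite[Chapter~14]{ON}.

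The glued space is thus a connected smooth solution of \eqref{EYMH}. It contains $\cM_{\mathfrak d}$ as an open subset, which is proper because $\mathcal D\neq\Omega$.
\end{proof}

\end{document}
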